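\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\pair}[1]{\langle #1 \rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Global fixed points in every dimension]{Global fixed points of mapping class group actions in every dimension}
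\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in large genus, every action of the pointed mapping class group on $\R^n$ by homeomorphisms has a global fixed point. The case of the plane is due to Chen and Salter, who used it to reprove Markovic's non-realizability theorem. More generally, on any given manifold with finitely generated homology, the global fixed set obeys Smith theory in large genus, and has the same Euler characteristic as the manifold.
\end{abstract}

\maketitle

\section{introduction}

This paper concerns actions of mapping class groups on manifolds by homeomorphisms. We extend the fixed point theorem of \cite{CS} from the plane to all dimensions.

Write $\Sigma_g$ for the closed oriented surface of genus $g$, and $\Sigma_{g,1}$ for the same surface with a marked point $x$. Their mapping class groups are $\Mod(\Sigma_g)$ and $\Mod(\Sigma_{g,1})\cong\Aut^+(\pi_1(\Sigma_g))$. The second group acts faithfully on the circle at infinity of $\pi_1(\Sigma_g)$. Taking cones and products, it acts faithfully on $\R^n$ for every $n\ge2$, however large the genus.

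Chen and Salter \cite{CS} show that every action of $\Mod(\Sigma_{g,1})$ on $\R^2$ has a global fixed point. From this they recover Markovic's theorem \cite{Mark} that $\Homeo_+(\Sigma_g)\to\Mod(\Sigma_g)$ does not split. On $\R^3$ they find an invariant line. Related results include the classification of actions on the circle \cite{MW} and a fixed point theorem for semisimple actions of $\Mod(\Sigma_g)$ on CAT(0) spaces \cite{Bridson}. The method that Bridson and Vogtmann \cite{BV} use for $\Aut(F_n)$ in all dimensions needs large elementary abelian subgroups, whereas every finite subgroup of $\Mod(\Sigma_{g,1})$ is cyclic. Our first result is the following. Throughout, the manifolds acted on are topological, connected, second countable and without boundary.

\begin{thm}\label{Rn}
Let $g\ge 6^{2n+5}$. Then every action of $\Mod(\Sigma_{g,1})$ by homeomorphisms on $\R^n$, or on any contractible $n$-manifold, has a global fixed point.
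\end{thm}

Behind this is a stronger phenomenon: the fixed set of the whole group is the fixed set of one element of prime-power order, which does not depend on the action. Let $b_p(X)$ denote the total dimension of the \v{C}ech cohomology $H^*(X;\F_p)$.

\begin{thm}\label{smith}
Let $p\ne q$ be primes and let $X$ be an $n$-manifold with $b_p(X),b_q(X)\le B$. Put $a=B(n+1)+1$, and let $g\ge 2(pq)^{2a}$. Then $\Mod(\Sigma_{g,1})$ has elements $\alpha_p,\alpha_q$ of orders $p^a,q^a$ such that every action on $X$ by homeomorphisms satisfies
\[
\Fix(\Mod(\Sigma_{g,1}))=\Fix(\alpha_p)=\Fix(\alpha_q).
\]
\end{thm}

Theorem \ref{Rn} follows at once.

\begin{proof}[Proof of Theorem \ref{Rn}]
Take $p=2$, $q=3$ and $B=1$, so that $a=n+2$. By Smith theory, a cyclic $2$-group acting on a contractible manifold has a nonempty fixed set.
\end{proof}

On other manifolds, Theorem \ref{smith} makes the mapping class group behave like a circle group.

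\begin{thm}\label{euler}
Let $X$ be a manifold with finitely generated integral homology. There is a prime $p$ such that, for all sufficiently large $g$, the global fixed set $F$ of any action of $\Mod(\Sigma_{g,1})$ on $X$ is a finite disjoint union of $\F_p$-cohomology manifolds, and
\[
b_p(F)\le b_p(X),\qquad \chi(F;\F_p)=\chi(X).
\]
In particular, if $\chi(X)\ne0$ then there is a global fixed point.
\end{thm}

This applies for instance to even-dimensional spheres and complex projective spaces. It has two consequences, the second of which is a higher-dimensional form of Markovic's theorem.

\begin{cor}\label{C1}
If $X$ has finitely generated homology and $\chi(X)\ne 0$, then for large $g$ every action of $\Mod(\Sigma_{g,1})$ on $X$ by $C^1$ diffeomorphisms is trivial.
\end{cor}

\begin{cor}\label{Nielsen}
If a manifold $N$ has finitely generated homology and $\chi(N)\neq0$, then for large $g$ there is no action of $\Mod(\Sigma_g)$ on $\Sigma_g\times N$ by homeomorphisms for which the projection to $\Sigma_g$ is equivariant up to homotopy.
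\end{cor}

These results rest on a theorem about periodic mapping classes of arbitrarily large order. We denote the centralizer of $f\in\Mod(\Sigma_{g,1})$ by $C(f)$.

\begin{thm}\label{main}
Let $M\ge2$ and $g\ge M^2+M+1$. There is an element $\alpha\in\Mod(\Sigma_{g,1})$ of order $M$ such that the following hold for all nontrivial $\beta,\gamma\in\pair\alpha$.
\begin{enumerate}
\item The element $\beta$ normally generates $\Mod(\Sigma_{g,1})$.
\item If $\beta$ and $\gamma$ have coprime orders, then $\pair{C(\beta),C(\gamma)}=\Mod(\Sigma_{g,1})$.
\item If $\beta$ and $\gamma$ have coprime orders and $\pair\beta\subsetneq\pair{\beta'}\subseteq\pair\alpha$, then $\gamma$ lies in the normal closure of $\beta'$ in $C(\beta)$.
\end{enumerate}
\end{thm}

Part (1) is a pointed version of a case of the theorem of Lanier and Margalit \cite{LM}. Chen and Salter prove (2) for particular elements of order $6$, and the idea of using two centralizers to make a fixed set invariant is theirs. Their argument needs the elements of orders $2$ and $3$ to have the same fixed set, and this fails from dimension $4$ on (Section \ref{section:examples}). Part (3) is what repairs it. The fixed sets along a long tower of $p$-th roots must stop shrinking at some step, and (3) then compares fixed sets belonging to different primes.

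Chen and Salter also ask whether the generation property (2) holds for every periodic class whose order is not a prime power \cite[Problem 1.6]{CS}. We show in Section \ref{section:examples} that it does not.

We do not determine the optimal genus in Theorem \ref{Rn}. Our bound is exponential in $n$, while the examples we know only force $g>n/2$.

\begin{qu}
For $g\ge3$ and $n<2g$, does every action of $\Mod(\Sigma_{g,1})$ on $\R^n$ have a global fixed point?
\end{qu}

Section \ref{section:models} constructs $\alpha$. Section \ref{section:curves} studies the curves on the quotient surface that lift to closed curves, and the group generated by the twists about them. Theorem \ref{main} is proved in Section \ref{section:proof}, and the statements about actions are deduced in Section \ref{section:actions}. We use \cite{FM} for standard facts on mapping class groups.

\section{Models}\label{section:models}

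We need a class of symmetries that exists in every large genus and is closed under taking powers.

\subsection{Branched covers}
Let $O$ be a closed oriented surface of genus $h\ge3$, with distinct points $z_1,\dots,z_{2s}$, where $s\ge1$. Put
\[
z=z_{2s},\qquad S=O\setminus\{z_1,\dots,z_{2s}\},\qquad S'=S\cup\{z\}.
\]
Let $m\ge2$. A class $\theta\in H^1(S;\Z/m\Z)$ is \emph{balanced} if it takes the value $(-1)^{i+1}$ on a small counterclockwise loop about $z_i$, for every $i$. A balanced class determines a $\Z/m\Z$-branched cover $\Sigma_g\to O$ with exactly one point over each $z_i$. We take the marked point $x$ to be the point over $z$. The Riemann--Hurwitz formula gives
\begin{equation}\label{RH}
g-1=m(h-1)+s(m-1).
\end{equation}

\begin{defn}[Standard symmetry]
A \emph{standard symmetry} of $\Sigma_{g,1}$ is a generator of the deck group of such a cover. We use the same letter for its mapping class, which also has order $m$.
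\end{defn}

\begin{lem}\label{standard}
If $g\ge m^2+m+1$, then $\Sigma_{g,1}$ has a standard symmetry of order $m$. Every nontrivial power of a standard symmetry is standard.
\end{lem}

\begin{proof}
Choose $1\le s\le m$ with $s\equiv 1-g \pmod m$. Then $g-1-s(m-1)$ is a multiple of $m$ and is at least $2m$. So \eqref{RH} has a solution with $h\ge3$.

The deck group acts freely away from its $2s$ fixed points. Its subgroup of order $d>1$ has a generator that rotates by $(-1)^{i+1}2\pi/d$ about the $i$-th of these points. The quotient map by this subgroup is therefore given by a balanced class. The quotient surface is a branched cover of $O$, so it has genus at least $3$.
\end{proof}

Let $\PMod(S)$ be the pure mapping class group. We identify $\Pi=\pi_1(S',z)$ with the point-pushing subgroup, which is the kernel of $\PMod(S)\to\PMod(S')$. If $\theta$ is balanced, $u\in\Pi$, and $c$ is an oriented closed curve in $S$, then
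\begin{equation}\label{push}
(u\cdot\theta)(c)=\theta(c)\pm\hat\imath(u,c),
\end{equation}
where $\hat\imath$ is algebraic intersection in $O$ and the sign is fixed. The difference of two balanced classes comes from $H^1(O;\Z/m\Z)$. By \eqref{push} and Poincar\'e duality, $\Pi$ acts transitively on balanced classes.

\subsection{The model surfaces}\label{section:slits}
By this transitivity, every standard symmetry has the following description. Write $O=V\cup D$, where $V$ has genus $h$ and one boundary component, and $D$ is a round disk. Place $z_1,\dots,z_{2s}$ from left to right on the horizontal diameter of $D$, and call the segments $[z_{2j-1},z_{2j}]$ \emph{slits}. The class $\theta$ counts crossings of the slits, with upward crossings positive.

Thus $\Sigma_g$ consists of $m$ copies of the slit surface, indexed by $t\in\Z/m\Z$. Crossing a slit upward leads from copy $t$ to copy $t+1$. We write $V_t$ for the lift of $V$ in copy $t$. The surfaces $V_t$ are disjoint, and the deck group permutes them simply transitively.

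For a compact subsurface $W$ containing no marked points, we write $\Mod(W)$ for the group of ambient mapping classes supported in $W$. If $W$ is connected of genus at least $3$, this group is perfect \cite[Theorem 5.2]{FM}. The next lemma is a classical commutator trick.

\begin{lem}\label{displace}
Let $W$ be connected of genus at least $3$, and let $K$ be a group of mapping classes normalized by $\Mod(W)$. If $K$ contains the class of a homeomorphism $f$ with $f(W)\cap W=\emptyset$, then $\Mod(W)\le K$.
\end{lem}

\begin{proof}
Let $v,w\in\Mod(W)$. The element $k=v(fv^{-1}f^{-1})$ lies in $K$, and its second factor commutes with $\Mod(W)$. Hence $[v,w]=[k,w]\in K$.
\end{proof}

\section{Admissible curves and chords}\label{section:curves}

Fix a standard symmetry $\beta$ of order $m$, with its data $O,S,\theta$. Let $\Lambda\le\PMod(S)$ be the stabilizer of $\theta$. A homeomorphism representing an element of $\Lambda$ lifts to $\Sigma_g$. The lifts fix $x$, commute with $\beta$, and differ by powers of $\beta$. Since isotopies lift as well, we get a homomorphism
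\[
\lambda:\Lambda\to C(\beta)/\pair\beta .
\]

\subsection{Admissible curves}
The terminology below is borrowed from the study of framed mapping class groups \cite{CaS}.

\begin{defn}[Admissible and lifted curves]
A simple closed curve $c\subset S$ is \emph{admissible} if it is nonseparating and $\theta(c)=0$. Its preimage in $\Sigma_{g,1}$ has $m$ components, which we call \emph{lifted curves}. We write $L$ for the subgroup of $\PMod(S)$ generated by the Dehn twists $T_c$ about admissible curves.
\end{defn}

The group $L$ is a normal subgroup of $\Lambda$.

\begin{lem}\label{transitive}
The group $\Lambda$ acts transitively on isotopy classes of admissible curves.
\end{lem}

\begin{proof}
Let $c,c'$ be admissible, and choose $f\in\PMod(S)$ with $f(c)=c'$. The class $f\cdot\theta-\theta$ comes from $H^1(O;\Z/m\Z)$ and vanishes on $c'$. It therefore equals $\hat\imath(u,\cdot)$ for some loop $u\in\Pi$ disjoint from $c'$. By \eqref{push}, one of the elements $u^{\pm1}f$ lies in $\Lambda$, and it takes $c$ to $c'$.
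\end{proof}

The following is the main step towards part (3) of Theorem \ref{main}.

\begin{prop}\label{index}
The group $\Lambda/L$ is finite, and every prime dividing its order divides $m$.
\end{prop}

\begin{proof}
Let $\Omega$ be the set of cosets $\PMod(S)/L$. To $\omega=fL$ we attach the balanced class $\theta_\omega=f\cdot\theta$. The identity $T_cf=fT_{f^{-1}(c)}$ shows that
\begin{equation}\label{fix}
T_c\,\omega=\omega\quad\text{whenever $c$ is nonseparating and }\theta_\omega(c)=0 .
\end{equation}

By \eqref{push}, each nonseparating curve can be made admissible by pushing $z$ across it several times. Twists about nonseparating curves generate $\PMod(S')$, so $L$ surjects onto $\PMod(S')$. Hence $\Pi$ acts transitively on $\Omega$. Let $P$ be the resulting permutation group. Since $|\Omega|=[\PMod(S):\Lambda]\cdot|\Lambda/L|$, it suffices to show that $P$ is finite and that every prime dividing $|P|$ divides $m$.

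Call two simple loops based at $z$ \emph{unlinked} if they meet only at $z$, do not cross there, and have linearly independent classes in $H_1(O;\Z)$. The last condition says that their union does not separate $O$.

\para{Step 1: unlinked loops commute in $P$}
Let $u,y$ be unlinked. Orient $y$ so that $u$ lies on its left near $z$. Let $y^+,y^-\subset S$ be the push-offs of $y$ to the left and to the right. As a mapping class, $y$ equals $(T_{y^-}T_{y^+}^{-1})^{\pm1}$. The loop $u$ is disjoint from $y^-$, so it commutes with $T_{y^-}$. The two push-offs cobound an annulus punctured at $z$, so
\[
\theta_\omega(y^-)=\theta_\omega(y^+)+\varepsilon
\]
for a sign $\varepsilon=\pm1$ that depends on neither $y$ nor $\omega$. We prove that $uy\omega=yu\omega$, for all $u,y,\omega$, by induction on the least integer $j\ge1$ with $\theta_\omega(y^-)=j\varepsilon$.

Suppose $j=1$. Then $\theta_\omega(y^+)=0$. Since $\hat\imath(u,y)=0$, also $\theta_{u\omega}(y^+)=0$. By \eqref{fix}, $y$ acts on both $\omega$ and $u\omega$ as $T_{y^-}^{\pm1}$, which commutes with $u$.

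Suppose $j>1$. Cutting $O$ along $u\cup y$ leaves a connected surface of genus $h-2\ge1$. So there is a simple loop $y_1$ in $S'$ that leaves $z$ and returns to $z$ on the right of $y$, otherwise misses $u\cup y$, and is such that $u\cup y\cup y_1$ does not separate. Orient $y_1$ so that $y$ lies on its left. Pushing the puncture $z_1$ along a loop that crosses $y_1$ once and misses $u\cup y$ changes $\theta_\omega(y_1^-)$ by $\pm1$. We may therefore arrange that $\theta_\omega(y_1^-)=\varepsilon$.

Now $y$ is homotopic to a concatenation $y_1y_2$, where $y_2$ is a simple loop and $y,y_1,y_2$ are the sides of an unpunctured triangle lying to the right of $y$. The pairs $u,y_1$ and $u,y_2$ are unlinked, with $u$ on the left in both cases. The curves $y^-,y_1^-,y_2^-$ bound a pair of pants in $S$, and $[y^-]=[y_1^-]+[y_2^-]$ in $H_1(S;\Z)$. Thus $\theta_\omega(y_2^-)=(j-1)\varepsilon$. Since $\hat\imath(y_1,y_2)=0$, the values on $y_1^-$ and $y_2^-$ do not change when $\omega$ is replaced by $y_1\omega$ or $y_2\omega$. The inductive hypothesis lets us move $u$ past each of the two factors of $y$ in turn. This gives $uy\omega=yu\omega$.

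\para{Step 2: $P$ is nilpotent}
Let $a\in\Pi$ be any nonseparating simple loop. Let $b$ be a simple loop that meets $a$ only at $z$ and crosses it there. Cut $S'$ along $a\cup b$, base the resulting surface at one corner, and let $\Pi_0\le\Pi$ be its fundamental group. This surface has positive genus, so $\Pi_0$ is generated by simple loops that do not separate it. Each of these is unlinked with $a$ and with $b$. By Step 1, $\Pi_0$ commutes with $a$ and $b$ in $P$.

The boundary word of the cut surface lies in both $\Pi_0$ and $\pair{a,b}$, and these two groups generate $\Pi$. So it is central in $P$. It is conjugate to $[a,b]^{\pm1}$, and hence $\zeta=[a,b]$ is central in $P$. It follows that $a$ commutes with all of $P$ modulo the center. Nonseparating simple loops generate $\Pi$, so $P$ is nilpotent of class at most $2$.

\para{Step 3: $a^{m^3}=1$ in $P$}
Keep the notation of Step 2. Let $c$ be a push-off of $a$, and set
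\[
\Omega_0=\{\omega\in\Omega:\theta_\omega(c)=0\}.
\]
By \eqref{push}, this set is nonempty and invariant under $b^m$. By \eqref{fix}, the element
\[
f=b^{-m}T_c\,b^mT_c^{-1}\in\Pi
\]
fixes $\Omega_0$ pointwise. Since $T_cbT_c^{-1}$ is a product of $b$ and $a^{\pm1}$, in $P$ we have $f=a^{\pm m}\zeta^{l}$ for some integer $l$. The commutator $[f,b^m]=\zeta^{\pm m^2}$ also fixes $\Omega_0$ pointwise.

A central element of a transitive permutation group is trivial as soon as it fixes one point. So $\zeta^{m^2}=1$, and consequently $a^{m^2}$ is central. Then $f^{m^2}=a^{\pm m^3}$ is central and fixes a point, so it is trivial too.

\medskip
We have shown that $P$ is a nilpotent group generated by finitely many elements of order dividing $m^3$. Such a group is finite, and its order involves only primes dividing $m$.
\end{proof}

\subsection{Chords}\label{section:chords}
We will need an explicit supply of lifted curves. Use the model of Section \ref{section:slits}. For $1\le k\le 2s-1$, let $d_k$ be a vertical chord of $D$ passing between $z_k$ and $z_{k+1}$, oriented upward. Let $d_k^t$ be its lift starting on $\partial V_t$. This arc ends on $\partial V_t$ if $k$ is even, and on $\partial V_{t+1}$ if $k$ is odd. The chords cut $D$ into $2s$ disks with one branch point each. So the complement in $\Sigma_g$ of all the $V_t$ and all the $d_k^t$ consists of $2s$ open disks $\Delta_1,\dots,\Delta_{2s}$, with $x\in\Delta_{2s}$.

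\begin{lem}\label{chords}
For each $t\in\Z/m\Z$, there are lifted curves of the following forms.
\begin{enumerate}
\item For $k$ even, the union of $d_k^t$ and a nonseparating arc in $V_t$.
\item For $k$ odd, the union of $d_k^t$, a parallel copy of $d_1^t$, a nonseparating arc in $V_t$, and a nonseparating arc in $V_{t+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), close up $d_k$ by a nonseparating arc in $V$. For (2), take $d_k$ and a parallel copy of $d_1$. Join their upper endpoints by an arc over one handle of $V$, and their lower endpoints by a disjoint arc over another. Both constructions give nonseparating simple closed curves. The first misses the slits, and the second crosses them once in each direction. So both are admissible, and their lifts are as described.
\end{proof}

\section{proof of Theorem \ref{main}}\label{section:proof}

We first show that the twists about lifted curves generate the whole mapping class group. The three parts of the theorem then follow quickly.

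\subsection{Stabilizations}
We use the following form of \cite[Lemma 4.2]{CS}. It holds because, after a change of coordinates, $c$ belongs to a Humphries generating system for $U^+$ whose other curves lie in $U$.

\begin{lem}[Stabilization]\label{stab}
Let $U\subset\Sigma_g\setminus\{x\}$ be a compact connected subsurface of genus at least $2$. Let $c\subset\Sigma_g\setminus\{x\}$ be a simple closed curve meeting $U$ in a single arc, which does not separate $U$. If $U^+$ is a regular neighborhood of $U\cup c$, then $\Mod(U^+)=\pair{\Mod(U),T_c}$.
\end{lem}

\begin{prop}\label{generate}
For any standard symmetry, the twists about lifted curves generate $\Mod(\Sigma_{g,1})$.
\end{prop}

\begin{proof}
Let $H$ be the group they generate. Every nonseparating curve in $V_t$ is lifted, so $\Mod(V_t)\le H$ for all $t$.

\para{Joining the sheets}
For $0\le t\le m-1$, let $U_t$ be the union of $V_0,\dots,V_t$ and thin bands along $d_1^0,\dots,d_1^{t-1}$. Suppose that $t\le m-2$ and $\Mod(U_t)\le H$. Let $c$ be the curve of Lemma \ref{chords}(2) with $k=1$. It meets $U_t$ in one nonseparating arc.

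Up to isotopy, $U_{t+1}$ is a neighborhood of the union of $U_t$ with $2h$ disjoint arcs. Each of these runs along $d_1^t$, follows a nonseparating arc of $V_{t+1}$, and returns along $d_1^t$. The group $\Mod(V_{t+1})$ is transitive on nonseparating arcs with given endpoints. So each of the $2h$ arcs, together with a nonseparating arc of $V_t$, forms a curve isotopic to $f(c)$ for some $f\in\Mod(V_{t+1})$. The twist about this curve lies in $H$. Applying Lemma \ref{stab} once for each arc gives $\Mod(U_{t+1})\le H$. By induction, $\Mod(U_{m-1})\le H$.

\para{The remaining chords}
The surface $U_{m-1}$ contains all of $\partial\Delta_1$ except for the arc $d_1^{m-1}$, and $x\notin\Delta_1$. Adding $\Delta_1$ and a band along $d_1^{m-1}$ therefore does not change its isotopy class in $\Sigma_g\setminus\{x\}$. The enlarged surface contains every $V_t$ and a band along every $d_1^t$.

Now add bands along the arcs $d_k^t$ with $k\ge2$, one at a time. At each stage, the curve of Lemma \ref{chords} that contains $d_k^t$ meets the current surface in a single arc. This arc is nonseparating, because a closed curve in $V_t$ crosses it once. So Lemma \ref{stab} applies at each stage, and the final surface $U$ satisfies $\Mod(U)\le H$. The complement of $U$ is a union of disks, one of which contains $x$. Hence $\Mod(U)=\Mod(\Sigma_{g,1})$.
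\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\alpha$ be a standard symmetry of order $M$, given by Lemma \ref{standard}. Its model provides a subsurface $W\subset\Sigma_g\setminus\{x\}$ of genus at least $3$ whose $M$ translates under $\pair\alpha$ are pairwise disjoint.

Let $\beta\in\pair\alpha$ have order $m>1$. It is standard by Lemma \ref{standard}, and from now on $S,\theta,\Lambda,L,\lambda$ refer to $\beta$. The surface $W$ projects homeomorphically onto a subsurface $\overline W\subset S$ on which $\theta$ vanishes. Nonseparating curves of $\overline W$ are admissible, and nonseparating curves of $W$ are lifted. Every $f\in\pair\alpha$ commutes with $\beta$ and fixes the ramification points. So it descends to an element $\bar f\in\Lambda$ with $\lambda(\bar f)=f\pair\beta$.

\para{Part (1)}
By Lemma \ref{displace}, the normal closure of $\beta$ contains $\Mod(W)$. It therefore contains every twist about a nonseparating curve, and these generate $\Mod(\Sigma_{g,1})$.

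\para{Part (2)}
Let $\Gamma=\pair{C(\beta),C(\gamma)}$. For $v,w\in\Mod(W)$, put
\[
\hat v=\prod_{f\in\pair\beta}fvf^{-1}\in C(\beta),\qquad
\hat w=\prod_{f\in\pair\gamma}fwf^{-1}\in C(\gamma).
\]
Since $\pair\beta\cap\pair\gamma$ is trivial, $W$ is the only translate of $W$ involved in both products. So $[\hat v,\hat w]=[v,w]$, and $\Mod(W)\le\Gamma$. In particular $\Gamma$ contains the twist about one lifted curve. By Lemma \ref{transitive}, $C(\beta)$ carries this curve to every other lifted curve. Proposition \ref{generate} now gives $\Gamma=\Mod(\Sigma_{g,1})$.

\para{Part (3)}
Let $K$ be the normal closure of $\beta'$ in $C(\beta)$. It contains $\beta$. The group $\overline K=\lambda^{-1}(K/\pair\beta)$ is normal in $\Lambda$ and contains $\bar\beta'$. Because $\beta'\notin\pair\beta$, the map $\bar\beta'$ moves $\overline W$ off itself. By Lemma \ref{displace}, $\overline K$ contains the twist about an admissible curve, and by Lemma \ref{transitive} it contains $L$.

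The order of $\bar\gamma$ is coprime to $m$. By Proposition \ref{index}, its image in $\Lambda/L$ is trivial. Thus $\bar\gamma\in\overline K$, that is, $\gamma\in K$. \qed

\section{Mapping class group actions on manifolds}\label{section:actions}

It remains to deduce Theorems \ref{smith} and \ref{euler} and the two corollaries. We end with some examples.

\subsection{Smith theory}
We use the following classical results; see \cite[Chapters I, III and V]{Borel} and \cite[Sections V.16, V.19 and V.20]{Bredon}.

\begin{thm}[Smith, Floyd]\label{classical}
Let $Y$ be a connected metrizable $\F_p$-cohomology manifold with $b_p(Y)<\infty$, and let $\Z/p\Z$ act on $Y$ with fixed set $F$.
\begin{enumerate}
\item We have $b_p(F)\le b_p(Y)$ and $\chi(F;\F_p)\equiv\chi(Y;\F_p)\pmod p$.
\item The set $F$ has finitely many components, each an $\F_p$-cohomology manifold. If the action is nontrivial, each component has dimension less than $\dim Y$.
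\end{enumerate}
\end{thm}

Chains of fixed sets of $p$-groups are known to have bounded length; compare \cite{CMPS}. We need only the cyclic case.

\begin{lem}\label{tower}
Let $X$ be an $n$-manifold with $b_p(X)\le B$, and let $a=B(n+1)+1$. Suppose that $\Z/p^a\Z$ acts on $X$, and let $F_i$ be the fixed set of the subgroup of order $p^i$. Then $F_i=F_{i+1}$ for some $0\le i<a$.
\end{lem}

\begin{proof}
The set $F_{i+1}$ is the fixed set of an action of $\Z/p\Z$ on $F_i$. By induction and Theorem \ref{classical}, each $F_i$ is a finite disjoint union of connected $\F_p$-cohomology manifolds $Y$ with $b_p(Y)<\infty$. Set
\[
\Phi_i=\sum_Y b_p(Y)(\dim Y+1),
\]
the sum being over the components of $F_i$. If a component $Y$ is not contained in $F_{i+1}$, then $Y\cap F_{i+1}$ contributes at most $b_p(Y)\dim Y$ to $\Phi_{i+1}$. So $F_{i+1}\ne F_i$ implies $\Phi_{i+1}<\Phi_i$. As $\Phi_0\le a-1$ and $\Phi_a\ge0$, this cannot happen $a$ times in a row.
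\end{proof}

\subsection{Proof of Theorem \ref{smith}}
Let $M=(pq)^a$. Then $g\ge 2M^2\ge M^2+M+1$, so we may take $\alpha$ as in Theorem \ref{main}. Put $\alpha_p=\alpha^{q^a}$ and $\alpha_q=\alpha^{p^a}$.

Consider an action on $X$. There is nothing to prove if it is trivial. Otherwise, Theorem \ref{main}(1) shows that $\pair\alpha$ acts faithfully. Apply Lemma \ref{tower} to $\alpha_p$ and to $\alpha_q$. We get elements $\beta,\beta',\gamma,\gamma'\in\pair\alpha$, of orders $p^i,p^{i+1},q^j,q^{j+1}$ respectively, with
\[
\Fix(\beta)=\Fix(\beta'),\qquad \Fix(\gamma)=\Fix(\gamma').
\]
Faithfulness gives $i,j\ge1$.

The group $C(\beta)$ acts on $\Fix(\beta)$, and $\beta'$ lies in the kernel of this action. By Theorem \ref{main}(3), so does $\gamma$. Hence $\Fix(\beta)\subseteq\Fix(\gamma)$. Exchanging the two primes gives the opposite inclusion. Call the common set $F$.

Both $C(\beta)$ and $C(\gamma)$ preserve $F$. By Theorem \ref{main}(2), all of $\Mod(\Sigma_{g,1})$ does. The kernel of its action on $F$ contains $\beta$, so by Theorem \ref{main}(1) it is the whole group. Therefore
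\[
\Fix(\Mod(\Sigma_{g,1}))\subseteq\Fix(\alpha_p)\subseteq F\subseteq\Fix(\Mod(\Sigma_{g,1})),
\]
and likewise for $\alpha_q$. \qed

\subsection{The remaining statements}

\begin{proof}[Proof of Theorem \ref{euler}]
There is a number $B$ with $b_p(X)\le B$ for all primes $p$. Choose primes $p>2B$ and $q\ne p$. For large $g$, Theorem \ref{smith} gives $F=\Fix(\alpha_p)$. Repeated use of Theorem \ref{classical} shows that $F$ is a finite disjoint union of $\F_p$-cohomology manifolds, that $b_p(F)\le b_p(X)$, and that $\chi(F;\F_p)\equiv\chi(X)\pmod p$. Both Euler characteristics have absolute value at most $B$, so they are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Once there is a fixed point, the argument is that of \cite{CS}. The derivative at a global fixed point is a homomorphism $\Mod(\Sigma_{g,1})\to\GL(n,\R)$, where $n=\dim X$. It is trivial when $g\ge3$ and $n<2g$ \cite[Theorem 1.1]{FH}. By Thurston's stability theorem \cite{Thurston}, a finitely generated group of $C^1$ diffeomorphisms of a connected manifold that fixes a point with trivial derivative is either trivial or surjects onto $\Z$. As $\Mod(\Sigma_{g,1})$ is perfect, the action is trivial.
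\end{proof}

\begin{proof}[Proof of Corollary \ref{Nielsen}]
Suppose there is such an action. Its homeomorphisms lift to the cover $X=\R^2\times N$. The group of all lifts is an extension of $\Mod(\Sigma_g)$ by the deck group $\pi_1(\Sigma_g)$, inducing the usual outer action. Since $\pi_1(\Sigma_g)$ has trivial center, conjugation identifies this group with $\Aut^+(\pi_1(\Sigma_g))\cong\Mod(\Sigma_{g,1})$. The manifold $X$ does not depend on $g$, and $\chi(X)\neq0$. For large $g$, Theorem \ref{euler} gives a point fixed by the deck group, which is impossible.
\end{proof}

\subsection{Examples}\label{section:examples}

\para{The hypotheses}
The genus in Theorem \ref{Rn} must grow with $n$. There is a crossed homomorphism $\kappa:\Mod(\Sigma_{g,1})\to H_1(\Sigma_g;\Z)$ whose restriction to $\pi_1(\Sigma_g)$ is a nonzero multiple of the abelianization \cite{Morita}. The formula $f\cdot v=f_*v+\kappa(f)$ defines an action on $\R^{2g}$ that contains nontrivial translations, and so has no global fixed point. The condition $\chi(X)\ne0$ cannot be dropped either: the diagonal action on a join of $k$ circles at infinity is an action on $S^{2k-1}$ without global fixed points, in every genus.

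\para{Elements of large order are needed}
Coning off the circle at infinity gives an action on $\C$, and hence on $\Sym^k(\C)\cong\C^k$. The only global fixed point is the origin. An element of order $m$ is conjugate to a rotation of $\C$ of order $m$, so its fixed set in $\C^k$ has real dimension $2\lfloor k/m\rfloor$. For $k=2$, the elements of orders $2$ and $3$ already have different fixed sets. In general, no element of order at most $k$ has the same fixed set as the whole group.

\para{The question of Chen and Salter}
Let $p\neq q$ be odd primes. Let $\Sigma_g$ be the smooth completion of the curve $w^p=v^q+1$, marked at its unique point at infinity. Here $g=(p-1)(q-1)/2\ge4$. Multiplying $v$ and $w$ by roots of unity gives an element $\alpha\in\Mod(\Sigma_{g,1})$ of order $pq$. The quotients of $\Sigma_g$ by $\alpha^p$ and by $\alpha^q$ are both spheres.

The spin structures on $\Sigma_g$ form an affine space over $H^1(\Sigma_g;\F_2)$. As $\alpha$ has odd order, it fixes one of them, say $\sigma$. By transfer, neither $\alpha^p$ nor $\alpha^q$ fixes a nonzero class in $H^1(\Sigma_g;\F_2)$. So $\sigma$ is the only spin structure fixed by either element, and both centralizers preserve it. The full mapping class group preserves no spin structure. Hence
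\[
\pair{C(\alpha^p),C(\alpha^q)}\ne\Mod(\Sigma_{g,1}).
\]

\end{document}
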